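\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Ex}{\mathbb{E}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cS}{\mathcal{S}}
\newcommand*{\join}{\vee}
\newcommand*{\meet}{\wedge}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

\title{An algorithm for weighted fractional matroid matching\\ beyond rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $L$ be a finite family of subsets of a matroid with rank function $r$. A \emph{fractional matching} is a vector $x\in\R_+^L$ such that $\sum_{l\in L}x_l\,r(F\cap l)\leq r(F)$ for all flats $F$. Gijswijt and Pap showed how to find a fractional matching of maximum weight in polynomial time when the members of $L$ have rank at most two.

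We solve this problem exactly, with polynomially many field operations, when the members of $L$ are subspaces of \emph{arbitrary dimension} of a vector space. For rational input in the bit model, we show that the problem is polynomial time equivalent to arithmetic circuit identity testing, already for subspaces of dimension at most three. In particular, membership in the Brascamp--Lieb polytope can be decided in randomized polynomial time. For general finite matroids, we replace lines by sets of any fixed rank that induce a modular matroid. To do so, we minimize submodular functions on products of finite modular lattices in polynomial time.
\end{abstract}

\section{Introduction}
Let $M$ be a matroid and let $L$ be a finite family of subsets of its ground set. A subfamily of $L$ is a \emph{matching} if the rank of its union is the sum of the ranks of its members. For \emph{lines}, that is, sets of rank one or two, Vande Vate \cite{VV} defined a linear relaxation, the fractional matroid matching polytope. Chang, Llewellyn and Vande Vate \cite{CLV} maximized the all-one function over this polytope in polynomial time, and Gijswijt and Pap \cite{GP} did so for arbitrary weights. For lines in a vector space, Oki and Soma \cite{OS} found faster randomized algorithms. Hirai, Iwamasa, Oki and Soma \cite{HIOS} gave a weighted algorithm whose bit complexity over $\Q$ is polynomial.

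The same relaxation can be written down for subspaces of any dimension, but it is then no longer half-integral. It has drawn attention because its face of perfect fractional matchings is the \emph{Brascamp--Lieb polytope}, the set of exponents for which a Brascamp--Lieb inequality holds with a finite constant \cite{BCCT,FSG}. Garg, Gurvits, Oliveira and Wigderson \cite{GGOW} test membership in this polytope in time polynomial in the common denominator of the exponents, which is exponential in their encoding length. The algorithms of Iwamasa, Oki and Soma \cite{IOS} for the more general semistability problem of quiver representations are pseudo-polynomial as well. The closest earlier work is a recent paper of Hirai \cite{Hirai26}, where the problem is called \emph{fractional subspace packing}. Counting field operations at unit cost, he gives an additive approximation scheme that is polynomial in $1/\epsilon$, and an exact algorithm that is exponential in the dimension. He records as open whether membership in the Brascamp--Lieb polytope is NP-hard or solvable in polynomial time.

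Our main result (Theorem \ref{main}) is an exact polynomial time algorithm, in the same model, for weighted fractional matching of subspaces of arbitrary dimension. It rests on a direct separation algorithm, something that was missing in \cite{GP} even for lines. The same algorithm decides semistability of quiver representations for weights written in binary. Over finite fields, the bit complexity is polynomial. Over $\Q$ we obtain a randomized polynomial time algorithm, and we prove that it can be replaced by a deterministic one if and only if arithmetic circuit identity testing is in P (Theorem \ref{rational}). Thus membership in the Brascamp--Lieb polytope is not NP-hard unless $\mathrm{NP}\subseteq\mathrm{BPP}$, while placing it in P would prove new circuit lower bounds, by the theorem of Kabanets and Impagliazzo \cite{KI}.

The theorem of Gijswijt and Pap does not need a linear representation, and for finite matroids we extend it in that generality too (Theorem \ref{general}). The only property of lines that is needed is that they induce modular matroids. The proof gives a polynomial time algorithm for minimizing a submodular function, given by an oracle, on a product of finite modular lattices. The question for which lattices this is possible goes back to Krokhin and Larose \cite{KL}. For modular lattices of height two, Kuivinen \cite{Kuivinen} found a pseudo-polynomial algorithm and Fujishige, Kir\'aly, Makino, Takazawa and Tanigawa \cite{FKMTT} a polynomial one.

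Our running times are polynomials of high degree, and we use the ellipsoid method to pass from separation to optimization. For lines, we claim no gain in speed over the algorithms cited above.

\section{Preliminaries}
Let $M$ be a matroid of finite rank on a possibly infinite set $E$, with rank function $r$. Let $L$ be a finite family of subsets of $E$ of positive rank, repetitions allowed. The \emph{degree vector} $a(F)\in\Z^L$ of a flat $F$ is given by
\begin{equation}
a(F)_l:=r(F\cap l).
\end{equation}
For lines this is the definition in \cite{GP}, except that there the coordinates belonging to lines of rank one are doubled, which only rescales variables. The \emph{fractional matchings} are the points of the polytope
\begin{equation}\label{polytope}
P_{M,L}:=\{x\in\R^L\mid x\geq 0,\ a(F)\cdot x\leq r(F)\text{ for all flats }F\},
\end{equation}
and such a point is \emph{perfect} if $a(E)\cdot x=r(E)$. Given $w\in\Q^L$, we wish to maximize $w\cdot x$ over $P_{M,L}$. With $r$ and $a$ extended linearly to finite formal sums $y=\sum_F y_FF$ of flats, the dual program is
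\begin{equation}\label{dual}
\min\{r(y)\mid y\geq 0,\ a(y)\geq w\}.
\end{equation}
By the \emph{linear case} we mean that $M$ is the matroid of all vectors of $E=K^N$ for a field $K$, and that the members of $L$ are subspaces, given by bases. The flats are then the subspaces of $E$, and $r$ is the dimension. We will prove the following three theorems.

\begin{theorem}\label{main}
In the linear case, a maximum weight fractional matching, and an optimal solution of (\ref{dual}) supported on a chain, can be found in deterministic polynomial time. The number of field operations is bounded by a polynomial in $N$ and $|L|$ alone.
\end{theorem}

\begin{theorem}\label{rational}
Consider the linear case with $K=\Q$, with all input in binary and time measured in bit operations. The following problems are equivalent under deterministic polynomial time Turing reductions:
\begin{itemize}
\item[(a)] finding a maximum weight fractional matching;
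\item[(b)] deciding whether a given vector is a perfect fractional matching;
\item[(c)] deciding whether an arithmetic circuit over $\Z$ computes the zero polynomial.
\end{itemize}
This remains true if the members of $L$ are required to have dimension at most three. In particular, (a) and (b) have randomized polynomial time algorithms with bounded error.
\end{theorem}

A matroid is \emph{modular} if $r(S)+r(T)=r(S\cup T)+r(S\cap T)$ for all its flats $S,T$. All matroids of rank at most two are modular.

\begin{theorem}\label{general}
Let $M$ be a finite matroid given by a rank oracle. Suppose that for each $l\in L$ the restriction $M|l$ is modular and its flats are listed in the input. Then a maximum weight fractional matching and an optimal solution of (\ref{dual}) can be found in deterministic polynomial time.
\end{theorem}
When the members of $L$ have bounded rank, the lists can be generated in polynomial time.

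\subsection*{Weighted modules}
Let $V$ be a vector space of dimension $n$ over $K$, and let $\cA\subseteq\mathrm{End}(V)$ be an algebra containing the identity. A \emph{submodule} is a subspace $W$ with $\cA W\subseteq W$. Given idempotents $e_1,\ldots,e_k\in\cA$, not necessarily orthogonal, and $\theta\in\Z^k$, we put
\begin{equation}\label{weight}
f(W):=\sum_{i=1}^k\theta_i\dim e_iW
\end{equation}
and call $(V,\cA,f)$ a \emph{weighted module}. We write $\|\theta\|:=\sum_i|\theta_i|$. Minima and maxima of $f$ are taken over the submodules of $V$. Algebras are stored by a linear basis, which is easily computed from generators since $\dim\cA\leq n^2$.

Formula (\ref{weight}) makes sense for every finite-dimensional $\cA$-module. If $U$ is a submodule of $W$, then $e_iW\cap U=e_iU$, and so
\begin{equation}\label{additive}
f(W)=f(U)+f(W/U).
\end{equation}
Hence $f(W)$ is the sum of the values of $f$ on the composition factors of $W$.

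\subsection*{Model of computation and tools}
Except in Theorem \ref{rational}, an arithmetic operation or equality test in $K$ counts as one step. Weights and fractional matchings are always written in binary, and work on them is counted in bit operations. The field is either an explicitly given finite field, or a fixed infinite field of which we can list as many distinct elements as we need (in characteristic zero, the integers).

We use three known algorithms. The first computes the noncommutative rank. For a space $\cS$ of linear maps, $\cS U$ denotes the span of the images of $U$.

\begin{theorem}[Ivanyos, Qiao and Subrahmanyam \cite{IQS}]\label{iqs}
Let $\cS$ be a space of linear maps $V_1\to V_2$, given by a basis, where $\dim V_1,\dim V_2\leq n$. Let $c$ be the maximum of $\dim U-\dim\cS U$ over the subspaces $U$ of $V_1$. If $|K|$ exceeds a certain polynomial in $n$, one can find in deterministic polynomial time a maximizer $U$, a positive integer $d\leq n+1$, and a map $\Phi:V_1^d\to V_2^d$ with all $d^2$ blocks in $\cS$, such that $\dim\ker\Phi=dc$.
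\end{theorem}
In \cite{IQS} the matrices are square; the form above follows by adding zero rows or columns. We assume that $K$ is large enough until the end of Section \ref{time}, where small fields are treated.

The second is the ellipsoid method \cite[Theorem 6.4.9 and Section 6.5]{GLS}. For polytopes defined by inequalities of known bounded encoding length, exact separation and exact optimization reduce to each other in polynomial time. With a separation oracle one finds either that the polytope is empty, or an optimal point $x$ together with a basic dual solution. The latter writes the objective as a nonnegative combination of linearly independent normals of inequalities that were returned by the oracle and are tight at $x$.

The third is due to Frank and Tardos \cite{FT}. Given $w\in\Q^m$ and a positive integer $R$, it finds in polynomial time a vector $\tilde w\in\Z^m$, of encoding length polynomial in $m$ and $\log R$, such that $w\cdot b$ and $\tilde w\cdot b$ have the same sign for all $b\in\Z^m$ with $\sum_i|b_i|\leq R$.

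\section{Two operations on weighted modules}
The first operation discards submodules that are far from optimal. It is efficient only when the weights are small. The second rewrites $f$ with weights that are no larger than $\max f-\min f$.

We start from the known reduction of the case of small weights to noncommutative rank (see \cite{DM,Huszar,IOS}), in the form that we need.

\begin{lemma}\label{small}
Let $(V,\cA,f)$ be a weighted module. In time polynomial in $n$, $k$ and $\|\theta\|$ one can find a minimizer of $f$, a positive integer $d$, idempotents $e_1^+,\ldots,e_p^+,e_1^-,\ldots,e_q^-\in\cA$ and a linear map $\Phi:V^-\to V^+$ such that every submodule $W$ satisfies $\Phi W^-\subseteq W^+$ and
\begin{equation}\label{excess}
d\,(f(W)-\min f)=\dim W^+-\dim W^-+\dim\ker\Phi.
\end{equation}
Here $W^+:=\bigoplus_{i=1}^pe_i^+W\subseteq V^p$ and $W^-:=\bigoplus_{j=1}^qe_j^-W\subseteq V^q$.
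\end{lemma}
\begin{proof}
At first, put $|\theta_i|$ copies of $e_i$ in the positive or the negative list, according to the sign of $\theta_i$. Then $f(W)=\dim W^+-\dim W^-$. Let $\cS$ be the space of maps $V^-\to V^+$ whose $(i,j)$ block lies in $e_i^+\cA e_j^-$ for all $i,j$.

For a submodule $W$ we have $\cS W^-\subseteq W^+$. Conversely, let $U$ be a subspace of $V^-$, and let $W$ be the submodule generated by all components of all vectors of $U$. Then $U\subseteq W^-$ and $\cS U=W^+$. So the number $c$ in Theorem \ref{iqs} equals $-\min f$, and a maximizer $U$ yields a minimizer $W$. Take $d$ and $\Phi$ from that theorem, and repeat both lists $d$ times.
\end{proof}

For a linear map $X:V^q\to V^p$ and subspaces $U,W$ of $V$, define the \emph{defect}
\begin{equation}
\delta(X;U,W):=\dim\big((XU^q+W^p)/W^p\big).
\end{equation}
It is zero if and only if every block $X_{ij}\in\mathrm{End}(V)$ maps $U$ into $W$. The next lemma is the key step. It makes all small defects vanish at once, by a change whose rank is bounded independently of $p$ and $q$. The argument is related to those used for locally linearly dependent operators (see \cite{BS}).

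\begin{lemma}\label{round}
Given $X:V^q\to V^p$ and a positive integer $s$, one can find, in time polynomial in $n,p,q$ and $s$, a map $X':V^q\to V^p$ with $\rank(X-X')\leq n^5s$ such that for all subspaces $U,W$ of $V$,
\begin{equation}
\delta(X;U,W)\leq s\quad\text{implies}\quad\delta(X';U,W)=0.
\end{equation}
\end{lemma}
\begin{proof}
For a linear form $\psi$ on $\mathrm{End}(V)$, let $X[\psi]$ be the $p\times q$ matrix with entries $\psi(X_{ij})$. The forms $\psi$ make up a space of dimension $n^2$. So the $j$th columns of all the matrices $X[\psi]$ form a subspace $C_j\subseteq K^p$ of dimension at most $n^2$.

Start with the subspace $Y:=0$ of $K^p$ and perform the following step $s$ times. Let $R_j$ be the space of those $\psi$ for which the $j$th column of $X[\psi]$ lies in $Y$. Choose greedily a set $J$ of at most $n^2$ indices with $\bigcap_{j\in J}R_j=\bigcap_{j=1}^qR_j$, and replace $Y$ by $Y+\sum_{j\in J}C_j$.

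If $\im X[\psi]\not\subseteq Y$ before a step, then some column of $X[\psi]$ with index in $J$ lies outside $Y$. This column enters $Y$, so $\dim(Y\cap\im X[\psi])$ increases. At the end we therefore have $\dim Y\leq n^4s$, and
\begin{equation}\label{captured}
\im X[\psi]\subseteq Y\quad\text{whenever }\rank X[\psi]\leq s.
\end{equation}

Let $\pi$ be a projection of $K^p$ with kernel $Y$. Identify $V^p$ with $K^p\otimes V$ and put $X':=(\pi\otimes 1)X$. Then $X'[\psi]=\pi X[\psi]$ for every $\psi$, and $X-X'=((1-\pi)\otimes1)X$ has rank at most $n\dim Y\leq n^5s$.

Suppose that $\delta(X;U,W)\leq s$. Take $u\in U$ and a linear form $\lambda$ on $V$ that vanishes on $W$, and let $\psi(B):=\lambda(Bu)$. The matrix $X[\psi]$ is the composition
\[
K^q\longrightarrow U^q\longrightarrow V^p/W^p\longrightarrow K^p
\]
of the maps given by $u$, $X$ and $\lambda$. The middle map has rank at most $s$. By (\ref{captured}) we get $X'[\psi]=0$, that is, $\lambda(X'_{ij}u)=0$ for all $i,j$. As $u$ and $\lambda$ were arbitrary, every block of $X'$ maps $U$ into $W$.
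\end{proof}

We apply this to a generalized inverse of $\Phi$. Such inverses are used to find exact optima in the method of Wong sequences \cite{IKQS}. After rounding, they describe the nearly optimal submodules.

\begin{proposition}\label{narrow}
Let $(V,\cA,f)$ be a weighted module and let $t$ be a positive integer. In time polynomial in $n$, $k$, $\|\theta\|$ and $t$, one can find an algebra $\cA'\supseteq\cA$ and $\cA'$-submodules $S\subseteq T$ with the following property. Let $\cM'$ be the family of $\cA'$-submodules between $S$ and $T$. Then for every $\cA$-submodule $W$,
\begin{equation}\label{sandwich}
f(W)\leq\min f+t\quad\Longrightarrow\quad W\in\cM'\quad\Longrightarrow\quad f(W)\leq\min f+3n^5t.
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma \ref{small}. Write $Z:=\ker\Phi$, and for a submodule $W$ write $\eta:=d\,(f(W)-\min f)$. Since $\dim W^-=\dim\Phi W^-+\dim(Z\cap W^-)$, equation (\ref{excess}) becomes
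\begin{equation}\label{eta}
\eta=\dim(W^+/\Phi W^-)+\dim\big((Z+W^-)/W^-\big).
\end{equation}
Choose $\Psi:V^+\to V^-$ with $\Phi\Psi\Phi=\Phi$, and put
\[
X_1:=1-\Psi\Phi,\qquad X_2:=1-\Phi\Psi,\qquad X_3:=\Psi.
\]
Then $\im X_1=Z$ and $\ker X_2=\im\Phi$. We regard the $X_i$ as maps between powers of $V$, by first applying the block diagonal projections $V^p\to V^+$ and $V^q\to V^-$ given by the two lists of idempotents. These projections send $W^p$ onto $W^+=W^p\cap V^+$ and $W^q$ onto $W^-=W^q\cap V^-$. Hence
\begin{align*}
\delta_1&:=\delta(X_1;V,W)=\dim\big((Z+W^-)/W^-\big),\\
\delta_2&:=\delta(X_2;W,0)=\dim X_2W^+,\\
\delta_3&:=\delta(X_3;W,W)=\dim\big((\Psi W^++W^-)/W^-\big).
\end{align*}
We claim that
\begin{equation}\label{compare}
\max\{\delta_1,\delta_2,\delta_3\}\leq\eta\leq\delta_1+\delta_2+\delta_3.
\end{equation}
By (\ref{eta}) we have $\eta=\dim(W^+/\Phi W^-)+\delta_1\geq\delta_1$. Since $X_2$ vanishes on $\Phi W^-$, we have $\delta_2\leq\dim(W^+/\Phi W^-)$. Since $\Psi\Phi W^-\subseteq W^-+Z$, we have $\delta_3\leq\dim(W^+/\Phi W^-)+\delta_1$. This proves the first inequality. For the second, consider the vectors $v\in W^+$ with $X_2v=0$ and $\Psi v\in W^-$. They form a subspace of codimension at most $\delta_2+\delta_3$ in $W^+$, and each of them satisfies $v=\Phi\Psi v\in\Phi W^-$. So $\dim(W^+/\Phi W^-)\leq\delta_2+\delta_3$, and (\ref{compare}) follows.

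Now apply Lemma \ref{round} with $s:=dt$ to $X_1,X_2,X_3$. Let $\cM'$ consist of the $\cA$-submodules $W$ with
\begin{equation}\label{exact}
\delta(X_1';V,W)=\delta(X_2';W,0)=\delta(X_3';W,W)=0.
\end{equation}
If $f(W)\leq\min f+t$, then each $\delta_i\leq s$ by (\ref{compare}), and so $W\in\cM'$. If $W\in\cM'$, then $\delta_i\leq\rank(X_i-X_i')\leq n^5dt$ for each $i$, and so $\eta\leq3n^5dt$. Dividing by $d$ gives (\ref{sandwich}).

Condition (\ref{exact}) says that $W$ contains the images of the blocks of $X_1'$, is annihilated by the blocks of $X_2'$, and is invariant under the blocks of $X_3'$. Let $\cA'$ be generated by $\cA$ and the blocks of $X_3'$. Let $S$ be the $\cA'$-submodule generated by the images of the blocks of $X_1'$, and let
\[
T:=\{v\in V\mid B\cA'v=0\text{ for every block $B$ of $X_2'$}\}.
\]
Then $\cM'$ is the family of $\cA'$-submodules $W$ with $S\subseteq W\subseteq T$. It contains the minimizers of $f$, so $S\subseteq T$.
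\end{proof}

After this operation $f$ varies little on the remaining submodules, but its weights are as large as before. The second operation repairs this, using idempotents of the enlarged algebra.

\begin{proposition}\label{reweight}
Let $(V,\cA,f)$ be a weighted module with $V\neq0$ and $\max f-\min f\leq\Delta$. In time polynomial in $n$, $k$ and the encoding length of $\theta$, one can find idempotents $c_1,\ldots,c_h\in\cA$, where $h\leq n$, and rationals $\mu_1,\ldots,\mu_h\in[-\Delta,\Delta]$ with denominators at most $n$, such that every submodule $W$ satisfies
\begin{equation}\label{newweights}
f(W)=\sum_{j=1}^h\mu_j\dim c_jW,\qquad\dim W=\sum_{j=1}^h\dim c_jW.
\end{equation}
\end{proposition}
\begin{proof}
The \emph{slope} of a nonzero module $G$ is $f(G)/\dim G$. Call $G$ \emph{homogeneous} if the $2k$ functions
\[
W\mapsto\pm\big(\dim G\cdot\dim e_iW-\dim e_iG\cdot\dim W\big)
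\]
vanish on all submodules $W$ of $G$. In that case, by (\ref{additive}), every composition factor of $G$ has the same slope as $G$.

These functions have the form (\ref{weight}), with the idempotents $e_i$ and $1$ and with weights of absolute value at most $n$. So Lemma \ref{small} minimizes them in polynomial time. They vanish at $0$ and at $G$. Hence we either learn that $G$ is homogeneous or find a submodule different from $0$ and $G$. Starting with $0\subset V$ and refining at most $n-1$ times, we obtain a chain of submodules with homogeneous successive quotients.

Let $\mu_1,\ldots,\mu_h$ be the distinct slopes of these quotients. By (\ref{additive}), $|\mu_j|\leq\Delta$. Let $G_j$ be the direct sum of the quotients of slope $\mu_j$, and let $I_j\subseteq\cA$ be the two-sided ideal annihilating $G_j$. The left module $\cA/I_j$ embeds in a direct sum of copies of $G_j$, so all its composition factors have slope $\mu_j$. For $i\neq j$, a composition factor of $\cA/(I_i+I_j)$ would have both slope $\mu_i$ and slope $\mu_j$. Therefore $I_i+I_j=\cA$.

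By the Chinese remainder theorem, some $b_j\in\cA$ acts as the identity on $G_j$ and as zero on every other $G_i$. It is found by solving linear equations. On $V$, the map $b_j$ is triangularizable with eigenvalues in $\{0,1\}$. So $c_j:=1-(1-b_j^n)^n$ is the projection onto its generalized eigenspace for the eigenvalue $1$. This is an idempotent of $\cA$ that acts on each $G_i$ as $b_j$ does.

Both identities in (\ref{newweights}) now hold for the composition factors of each $G_i$. By the Jordan--H\"older theorem, every composition factor of $W$ is isomorphic to one of these. The proposition follows by (\ref{additive}).
\end{proof}

\section{Algorithm for a minimum weight submodule}
Alternating the two operations gives the following result.

\begin{theorem}\label{module}
Let $(V,\cA,f)$ be a weighted module. The inclusionwise smallest minimizer of $f$ can be found in deterministic time polynomial in $n$, $k$ and the encoding length of $\theta$.
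\end{theorem}

A representation of a quiver, cycles allowed, is a module over the algebra generated by its arc maps and vertex projections. So Theorem \ref{module} optimizes a linear function of the dimension vector over all subrepresentations. This is the problem solved in \cite{IOS} for acyclic quivers and weights in unary.

The plan is familiar from minimum cost flows \cite{Tardos}: solve a rounded problem, and deduce constraints that every optimal solution satisfies. Here the constraints are new linear maps under which the solution must be invariant.

Let $n$ denote the dimension of the input module. The algorithm maintains a weighted module $(V,\cA,f)$, where $V$ is a subquotient of the input space, and a number $\Delta$. The weights $\theta$ never change, and the $e_i$ are the maps induced by the input idempotents. At the start $\Delta:=n\|\theta\|$. In each iteration there are two cases.

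\textbf{Case 1:} $\Delta<1$ or $V=0$. Output the subspace of the input space that corresponds to the zero subspace of $V$, and stop.

\textbf{Case 2:} Otherwise, compute $c_j$ and $\mu_j$ by Proposition \ref{reweight}, and put
\begin{equation}
\epsilon:=\frac{\Delta}{8n^6},\qquad g(W):=\sum_{j=1}^h\lfloor\mu_j/\epsilon\rfloor\dim c_jW.
\end{equation}
Apply Proposition \ref{narrow} to $(V,\cA,g)$ with $t:=n$, obtaining $\cA'$, $S$ and $T$. Replace $V$ by $T/S$, replace $\cA$ by the algebra that $\cA'$ induces on $T/S$, and replace $\Delta$ by $\Delta/2$.

The analysis, which proves Theorem \ref{module}, is given in Section \ref{time}.

\subsection*{From submodules to fractional matchings}
\begin{proof}[Proof of Theorem \ref{main}]
We first solve the separation problem for a rational vector $x$. We may assume that $x\geq0$. Let $V$ be the external direct sum $E\oplus\bigoplus_{l\in L}l$. Let $\cA$ be generated by the projections onto the summands and, for each $l$, the map that includes the summand $l$ into the summand $E$ and is zero on the other summands. The submodules are the spaces $W=F\oplus\bigoplus_lU_l$ with $U_l\subseteq F\cap l$. After multiplication by a common denominator, the function
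\[
f(W):=\dim F-\sum_{l\in L}x_l\dim U_l
\]
has the form (\ref{weight}). For fixed $F$, the choice $U_l=F\cap l$ is optimal. So Theorem \ref{module} finds a flat $F$ minimizing $r(F)-a(F)\cdot x$, which solves the separation problem.

Let $m:=|L|$. The inequalities in (\ref{polytope}) have integer coefficients of absolute value at most $N$. Replace $w$ by the Frank--Tardos vector $\tilde w$ for $R:=m!\,N^m$, and apply the ellipsoid method to $\tilde w$. This takes a number of field operations polynomial in $N$ and $m$. It gives a point $x\in P_{M,L}$ and writes $\tilde w$ as a nonnegative combination of independent normals of inequalities tight at $x$. Complete these normals to a basis of $\Q^L$ with unit vectors. By Cramer's rule and the choice of $R$, the coordinates of $w$ and of $\tilde w$ in this basis have the same signs. Hence $x$ is optimal for $w$, and the coordinates of $w$ give an optimal solution of (\ref{dual}) that uses at most $m$ flats.

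To obtain a chain, we insert these flats one at a time. Suppose that $y\geq0$ is supported on a chain and that $\lambda F$ is to be added. By Gaussian elimination, find a basis $B$ of $E$ such that $F$ and all members of the chain are spanned by subsets of $B$. For $b\in B$, let $u_b$ be the total coefficient in $y+\lambda F$ of the flats containing $b$. Write $u$ as a nonnegative combination of the incidence vectors of its upper level sets, and let $y'$ be the same combination of their spans. Then $y'$ is supported on a chain and $r(y')=\sum_bu_b=r(y+\lambda F)$.

For each $l$, the function $I\mapsto\dim(l\cap\mathrm{span}\,I)$ on the subsets of $B$ is supermodular and vanishes at $\emptyset$. Its Lov\'asz extension is therefore concave and positively homogeneous \cite{Lovasz}. The value of this extension at $u$ is $a(y')_l$, so $a(y')\geq a(y+\lambda F)$. All coefficients keep their common denominator and are bounded by the optimal value, so their size remains polynomial.
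\end{proof}

Adding the equation $a(E)\cdot x=r(E)$ to the separation routine, we can also optimize over the perfect fractional matchings, or find that there are none.

\section{Correctness and running time}\label{time}
\begin{proof}[Proof of Theorem \ref{module}]
At each stage, the submodules of the current module correspond to a family $\cM$ of submodules of the input module. By (\ref{additive}), the current function $f$ and the input function differ by a constant under this correspondence. We show that
\begin{equation}\label{invariant}
\text{$\cM$ contains all minimizers of the input function, and }\max f-\min f\leq\Delta.
\end{equation}
This is clear at the start. Suppose that it holds before an iteration in Case 2. By (\ref{newweights}), every submodule $W$ of the current module satisfies
\begin{equation}\label{approx}
0\leq f(W)-\epsilon g(W)\leq\epsilon n.
\end{equation}
If $W^*$ minimizes $f$, then for every $W$ we have
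\[
\epsilon g(W^*)\leq f(W^*)\leq f(W)\leq\epsilon g(W)+\epsilon n.
\]
So $g(W^*)\leq\min g+n$, and $W^*$ belongs to the family $\cM'$ of Proposition \ref{narrow}. On $\cM'$, any two values of $g$ differ by at most $3n^6$. By (\ref{approx}), any two values of $f$ on $\cM'$ differ by at most
\[
\epsilon(3n^6+n)\leq4n^6\epsilon=\Delta/2.
\]
This proves (\ref{invariant}).

The function $f$ takes integer values. So when Case 1 is reached, $f$ is constant on $\cM$. By (\ref{invariant}), $\cM$ is then exactly the family of minimizers, and the algorithm outputs its smallest member.

There are $O(\log(2+n\|\theta\|))$ iterations. In each of them the module has dimension at most $n$ and the algebra has dimension at most $n^2$. The function $g$ has at most $n$ weights, each of absolute value at most $8n^6$. Hence Proposition \ref{narrow} takes time polynomial in $n$. Together with Proposition \ref{reweight}, this shows that an iteration takes polynomial time.

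It remains to consider small fields. Theorem \ref{iqs} is only applied to spaces of dimension polynomial in $n$. If $K$ is too small for this, we construct an extension $K'$ whose size is sufficient and still polynomial in $n$, and run the algorithm over $K'$. The Galois group of $K'$ over $K$ permutes the submodules and preserves $f$, so it fixes the smallest minimizer. The reduced echelon basis of that minimizer therefore has entries in $K$. Since every submodule over $K$ extends to one over $K'$ of the same weight, this basis spans the smallest minimizer over $K$.
\end{proof}

\section{Bit complexity over the rationals}
An \emph{integer program} in this section is a straight-line program that starts from $1$ and $-1$ and uses additions and multiplications. Deciding whether its output is zero is polynomial time equivalent to problem (c) of Theorem \ref{rational} \cite{ABKM}, and this problem is in coRP \cite{Schonhage}. The next proposition encodes it as a membership question.

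\begin{proposition}\label{hard}
Given an integer program with output $c$, one can construct in polynomial time a family $L$ of subspaces of dimension at most three in a space $E=\Q^N$, and a vector $x\in\Q_+^L$ with $a(E)\cdot x=N$, such that $x$ is a fractional matching if and only if $c\neq0$.
\end{proposition}
\begin{proof}
We first replace arithmetic by sums and intersections of subspaces of $\Q^3$, using the classical construction of von Staudt. Write $\langle v\rangle$ for the span of $v$, let $z_1,z_2,z_3$ be the coordinates, and represent a number $b$ by $[b]:=\langle b,0,1\rangle$. For all $b,b'$ we have
\begin{align*}
([b]+\langle0,1,1\rangle)\cap\{z_3=0\}&=\langle b,-1,0\rangle,\\
([b']+\langle1,-1,0\rangle)\cap\{z_1=0\}&=\langle0,b',1\rangle,\\
([b']+\langle0,1,0\rangle)\cap\{z_2=z_3\}&=\langle b',1,1\rangle,\\
(\langle0,b',1\rangle+\langle b,-1,0\rangle)\cap\{z_2=0\}&=[bb'],\\
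(\langle b',1,1\rangle+\langle b,-1,0\rangle)\cap\{z_2=0\}&=[b+b'].
\end{align*}
Each sum here has dimension two. We thus obtain instructions for a sequence $Y_1,\ldots,Y_t$ of subspaces. Each $Y_j$ is a \emph{constant} $\langle v_j\rangle$ with $v_j\in\{0,\pm1\}^3$, or the sum of two earlier terms, or the intersection of two earlier terms. For $j<t$, the dimension of $Y_j$ is known without running the program. The last term is $Y_t=[c]\cap[0]$, which has dimension one if $c=0$ and dimension zero otherwise.

Let $V_0$ and $V_{t+1}$ be copies of $\Q$, and let $V_1,\ldots,V_t$ be copies of $\Q^3$. We introduce the following linear maps, called \emph{arcs}.
\begin{itemize}
\item If $Y_j$ is a constant, the map $V_0\to V_j$ sending $1$ to $v_j$.
\item If $Y_j=Y_i+Y_{i'}$, the identity maps $V_i\to V_j$ and $V_{i'}\to V_j$.
\item If $Y_j=Y_i\cap Y_{i'}$, the identity maps $V_j\to V_i$ and $V_j\to V_{i'}$.
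\item For $0\leq j\leq t$ and each unit vector of $V_j$, the map $V_{t+1}\to V_j$ sending $1$ to that vector.
\end{itemize}
Put $E:=\bigoplus_jV_j$. Call $W=\bigoplus_jW_j$, where $W_j\subseteq V_j$, \emph{closed} if each arc $V_i\to V_j$ maps $W_i$ into $W_j$. Let $\theta(W):=\sum_j\theta_j\dim W_j$, with the following weights. For $1\leq j\leq t$, take $\theta_j:=-4^{t-j}$ if $Y_j$ is an intersection and $\theta_j:=4^{t-j}$ otherwise. Take $\theta_0:=-\sum_{j=1}^{t-1}\theta_j\dim Y_j$, and choose $\theta_{t+1}$ so that $\theta(E)=0$. We claim that
\begin{equation}\label{minclosed}
\min\{\theta(W)\mid W\text{ closed}\}=-\dim Y_t.
\end{equation}
The space $Y:=V_0\oplus Y_1\oplus\cdots\oplus Y_t\oplus0$ is closed and attains this value. Let $W$ be any closed space. If $W_{t+1}\neq0$, then $W=E$ and $\theta(W)=0$. Otherwise, let $W':=Y$ if $W_0\neq0$, and $W':=0$ if $W_0=0$. Suppose that $W\neq W'$, and let $j$ be the first index at which they differ. The arcs force $W_j\subsetneq W'_j$ if $Y_j$ is an intersection, and $W_j\supsetneq W'_j$ otherwise. Hence
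\[
\theta(W)-\theta(W')\geq4^{t-j}-3\sum_{i=j+1}^t4^{t-i}=1,
\]
which proves (\ref{minclosed}).

Let $L$ consist of the spaces $V_j$ and the graphs $\Gamma_\alpha:=\{v+\alpha v\mid v\in V_i\}$ of the arcs $\alpha:V_i\to V_j$. Let $A$ be the number of arcs and $o_j$ the number of arcs leaving $V_j$. With $\gamma:=1/(2A)$ and $\Theta:=3\|\theta\|$, define
\[
x_{\Gamma_\alpha}:=\gamma,\qquad x_{V_j}:=1-\gamma o_j-\gamma\theta_j/\Theta>0.
\]
For a subspace $F$ of $E$, put $W_j:=F\cap V_j$, $W:=\bigoplus_jW_j$ and $h:=\dim F-\dim W$. The number
\[
\nu(W):=\sum_{\alpha:V_i\to V_j}\big(\dim W_i-\dim(W\cap\Gamma_\alpha)\big)
\]
is a nonnegative integer, and it is zero precisely when $W$ is closed. Since $\dim(F\cap\Gamma_\alpha)\leq\dim(W\cap\Gamma_\alpha)+h$, we find
\begin{equation}\label{slack}
\dim F-a(F)\cdot x\geq h/2+\gamma\big(\nu(W)+\theta(W)/\Theta\big),
\end{equation}
with equality when $h=0$. Taking $F=E$ gives $a(E)\cdot x=N$. As $|\theta(W)|\leq\Theta$, it also follows that $x$ is a fractional matching if and only if $\theta(W)\geq0$ for every closed $W$. By (\ref{minclosed}), this happens if and only if $c\neq0$.
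\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Run the algorithm of Theorem \ref{main}, or its separation routine, without writing out any field element. Instead, represent each field element by two lines of one growing integer program, computing a numerator and a denominator. An input number or integer constant needs a number of lines linear in its encoding length. A field operation adds a bounded number of lines, and an equality test asks whether an integer program has output zero. The fractional matching itself is computed in binary. So (a) and (b) reduce to (c).

By Proposition \ref{hard}, problem (c) reduces to (b), and also to membership in $P_{M,L}$, for subspaces of dimension at most three. Membership in $P_{M,L}$ reduces to (a) for the same family $L$ by the ellipsoid method. The last assertion of the theorem follows by repeating each randomized zero test often enough.
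\end{proof}

The implicit representation of numbers cannot be avoided in separation. If $c=0$, then (\ref{slack}) and the proof of (\ref{minclosed}) show that $Y$ is the only flat whose inequality $x$ violates. If the program computes $2^{2^j}$ by repeated squaring on its way to $c$, then every basis of $Y$ has encoding length exponential in $j$.

\subsection*{Brascamp--Lieb polytopes}
Let $B_1,\ldots,B_m$ be rational matrices of full row rank with $N$ columns. By \cite{BCCT}, their Brascamp--Lieb polytope consists of the vectors $x\geq0$ with $\sum_ix_i\rank B_i=N$ and $\dim U\leq\sum_ix_i\dim B_iU$ for all subspaces $U\subseteq\R^N$. If $l_i$ is the row space of $B_i$, then $\dim B_iU=\dim l_i-\dim(l_i\cap U^\perp)$. So these vectors are the perfect fractional matchings of $l_1,\ldots,l_m$ over $\R$. On rational input, our separation routine performs the same computation over $\R$ as over $\Q$, so the two fields give the same polytope. Membership in the Brascamp--Lieb polytope is therefore problem (b) of Theorem \ref{rational}.

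\section{Algorithm for general matroids}
Without a representation, we solve the separation problem by means of the following theorem. A function $f$ on a lattice is \emph{submodular} if $f(S)+f(T)\geq f(S\join T)+f(S\meet T)$ for all $S,T$.

\begin{theorem}\label{sfm}
Let $D_1,\ldots,D_m$ be explicitly given finite modular lattices. Let $f:D_1\times\cdots\times D_m\to\Z$ be a submodular function given by a value oracle, with a known bound $|f|\leq\beta$. Then a minimizer of $f$ can be found in time polynomial in $\sum_i|D_i|$ and $\log\beta$.
\end{theorem}

We denote the least and greatest elements of a finite lattice by $0$ and $1$. The height function $\rho$ of a modular lattice satisfies $\rho(S)+\rho(T)=\rho(S\join T)+\rho(S\meet T)$. For a submodular function $f$ and a chain $C$ of the form $0=C_0<\cdots<C_k=1$, we have
\begin{equation}\label{telescope}
f(U)\geq f_C(U):=f(0)+\sum_{j=1}^k\big[f((U\meet C_j)\join C_{j-1})-f(C_{j-1})\big].
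\end{equation}
Indeed, submodularity for the pair $U\meet C_j$, $C_{j-1}$ shows that the $j$th term is at most $f(U\meet C_j)-f(U\meet C_{j-1})$.

We choose chains in the manner of Harder and Narasimhan \cite{HN}. Let $h$ be a function on a finite modular lattice. Put $H_0:=0$. As long as $H_{j-1}\neq1$, choose $H_j>H_{j-1}$ so as to maximize
\[
s_j:=\frac{h(H_j)-h(H_{j-1})}{\rho(H_j)-\rho(H_{j-1})}.
\]
We call the result a \emph{slope chain} of $h$. The maximality gives $s_1\geq s_2\geq\cdots$ and
\begin{equation}\label{slope}
h(Y)-h(H_{j-1})\leq s_j\big(\rho(Y)-\rho(H_{j-1})\big)\quad\text{for all }Y\geq H_{j-1}.
\end{equation}
The next lemma is a form of Jensen's inequality. It is related to the convexity of the Lov\'asz extension on modular lattices, proved by Hirai \cite{Hirai18}.

\begin{lemma}\label{jensen}
Let $U$ be a random element of a finite modular lattice. Suppose that $\Ex\rho(U\meet Y)\leq s\rho(Y)$ for all $Y$, with equality for $Y=1$. Then every submodular function $\phi$ satisfies $\Ex\phi(U)-\phi(0)\geq s(\phi(1)-\phi(0))$.
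\end{lemma}
\begin{proof}
Take a slope chain $H_0<\cdots<H_k$ of $h:=-\phi$. By (\ref{telescope}), (\ref{slope}) and the modularity of $\rho$,
\begin{align*}
h(U)-h(0)&\leq\sum_{j=1}^ks_j\big(\rho(U\meet H_j)-\rho(U\meet H_{j-1})\big)\\
&=\sum_{j=1}^{k-1}(s_j-s_{j+1})\rho(U\meet H_j)+s_k\rho(U).
\end{align*}
The differences $s_j-s_{j+1}$ are nonnegative. So the expectation of the last expression is at most $s$ times its value at $U=1$, and that value is $h(1)-h(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sfm}]
Call a chain from $0$ to $1$ in the product \emph{simple} if each of its steps changes a single coordinate. For a simple chain $C$, each term of the sum in (\ref{telescope}) depends on one coordinate of $U$ only. Hence, for a random $U$, the expectation $\Ex f_C(U)$ is an affine function of the tuple $\xi=(\xi_1,\ldots,\xi_m)$ of the distributions of $U_1,\ldots,U_m$. We denote it by $f_C(\xi)$. Its coefficients are integers of polynomial size that can be computed in polynomial time.

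We claim that for a given rational $\xi$, one can find in polynomial time a simple chain $C$ with
\begin{equation}\label{cut}
f_C(\xi)\geq\min_jf(C_j).
\end{equation}
For each $i$, compute by enumeration a slope chain of $h_i(Y):=\Ex\rho(U_i\meet Y)$ on $D_i$. Consider one of its steps $H<H'$, with slope $s$, and let $U':=(U_i\meet H')\join H$. For $H\leq Y\leq H'$, the modular law gives $U'\meet Y=(U_i\meet Y)\join H$, and so
\[
\rho(U'\meet Y)-\rho(H)=\rho(U_i\meet Y)-\rho(U_i\meet H).
\]
Taking expectations and using (\ref{slope}), we see that $U'$ and $s$ satisfy the hypothesis of Lemma \ref{jensen} in the interval $[H,H']$. The case $Y=H'$ also shows that $0\leq s\leq1$.

Merge the steps of the $m$ slope chains in order of nonincreasing slope, keeping the order within each chain. This gives a simple chain $C_0<\cdots<C_k$ with slopes $1\geq s_1\geq\cdots\geq s_k\geq0$. Applying Lemma \ref{jensen} to the restriction of $f$ to each interval $[C_{j-1},C_j]$, we get
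\[
f_C(\xi)\geq f(C_0)+\sum_{j=1}^ks_j\big(f(C_j)-f(C_{j-1})\big).
\]
The right-hand side is a convex combination of $f(C_0),\ldots,f(C_k)$. This proves (\ref{cut}).

For an integer $\alpha$, let $Q_\alpha$ be the polytope of all tuples $\xi$ of distributions with $f_C(\xi)\leq\alpha$ for every simple chain $C$. If $f(U)\leq\alpha$ for some $U$, then by (\ref{telescope}) the point masses at $U_1,\ldots,U_m$ form a point of $Q_\alpha$.

Run the ellipsoid method on $Q_\alpha$. A query that is not a tuple of distributions is separated directly. For any other query $\xi$, compute $C$ as in (\ref{cut}). If $f_C(\xi)>\alpha$, return this violated inequality. Otherwise some $C_j$ has $f(C_j)\leq\alpha$, and we stop. If we never stop in this way, then all our answers are those of a valid separation oracle. The method then either reports that $Q_\alpha$ is empty, so that $\min f>\alpha$, or returns a point of $Q_\alpha$, to which we apply (\ref{cut}) once more. Thus in polynomial time we find an element of value at most $\alpha$ whenever there is one. Binary search on $\alpha\in[-\beta,\beta]$ finishes the proof.
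\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By the ellipsoid method, it suffices to solve the separation problem for a rational vector $x\geq0$. Let $D_l$ be the lattice of flats of $M|l$, which is modular. On $\prod_{l\in L}D_l$ define
\[
f(U):=r\Big(\bigcup_{l\in L}U_l\Big)-\sum_{l\in L}x_l\,r(U_l).
\]
The first term is submodular. Indeed, $\bigcup_l(U_l\join U'_l)$ has the same closure as the union of $\bigcup_lU_l$ and $\bigcup_lU'_l$, while $\bigcup_l(U_l\meet U'_l)$ is contained in their intersection. The remaining terms are modular by assumption. So, after clearing denominators, Theorem \ref{sfm} finds a minimizer $U$ of $f$.

Let $F$ be the closure of $\bigcup_lU_l$. Since $U_l\subseteq F\cap l$, every flat $F'$ of $M$ satisfies
\[
r(F)-a(F)\cdot x\leq f(U)\leq f\big((F'\cap l)_{l\in L}\big)\leq r(F')-a(F')\cdot x.
\]
Hence either $x$ violates the inequality of $F$, or $x$ is a fractional matching.
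\end{proof}

\begin{thebibliography}{99}
\bibitem{ABKM} E. Allender, P. B\"urgisser, J. Kjeldgaard-Pedersen and P.B. Miltersen, On the complexity of numerical analysis, \textit{SIAM J. Comput.} 38 (2009), 1987--2006.
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, The Brascamp--Lieb inequalities: finiteness, structure and extremals, \textit{Geom. Funct. Anal.} 17 (2008), 1343--1415.
\bibitem{BS} M. Bre\v{s}ar and P. \v{S}emrl, On locally linearly dependent operators and derivations, \textit{Trans. Amer. Math. Soc.} 351 (1999), 1257--1275.
\bibitem{CLV} S. Chang, D.C. Llewellyn and J.H. Vande Vate, Matching 2-lattice polyhedra: finding a maximum vector, \textit{Discrete Math.} 237 (2001), 29--61.
\bibitem{DM} H. Derksen and V. Makam, Polynomial degree bounds for matrix semi-invariants, \textit{Adv. Math.} 310 (2017), 44--63.
\bibitem{FT} A. Frank and \'E. Tardos, An application of simultaneous Diophantine approximation in combinatorial optimization, \textit{Combinatorica} 7 (1987), 49--65.
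\bibitem{FSG} C. Franks, T. Soma and M.X. Goemans, Shrunk subspaces via operator Sinkhorn iteration, \textit{Proc. SODA 2023}.
\bibitem{FKMTT} S. Fujishige, T. Kir\'aly, K. Makino, K. Takazawa and S. Tanigawa, Minimizing submodular functions on diamonds via generalized fractional matroid matchings, \textit{J. Combin. Theory Ser. B} 157 (2022), 294--345.
\bibitem{GGOW} A. Garg, L. Gurvits, R. Oliveira and A. Wigderson, Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling, \textit{Geom. Funct. Anal.} 28 (2018), 100--145.
\bibitem{GP} D. Gijswijt and G. Pap, An algorithm for weighted fractional matroid matching, \textit{J. Combin. Theory Ser. B} 103 (2013), 509--520.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver, \textit{Geometric Algorithms and Combinatorial Optimization}, Springer, 1988.
\bibitem{HN} G. Harder and M.S. Narasimhan, On the cohomology groups of moduli spaces of vector bundles on curves, \textit{Math. Ann.} 212 (1975), 215--248.
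\bibitem{Hirai18} H. Hirai, L-convexity on graph structures, \textit{J. Oper. Res. Soc. Japan} 61 (2018), 71--109.
\bibitem{Hirai26} H. Hirai, Horospherically convex optimization for fractional subspace packing and its applications, arXiv:2608.13972 (2026).
\bibitem{HIOS} H. Hirai, Y. Iwamasa, T. Oki and T. Soma, Algebraic combinatorial optimization on the degree of determinants of noncommutative symbolic matrices, arXiv:2310.15502.
\bibitem{Huszar} A. Huszar, Non-commutative rank and stability of quiver representations, preprint (2021).
\bibitem{IKQS} G. Ivanyos, M. Karpinski, Y. Qiao and M. Santha, Generalized Wong sequences and their applications to Edmonds' problems, \textit{J. Comput. System Sci.} 81 (2015), 1373--1386.
\bibitem{IQS} G. Ivanyos, Y. Qiao and K.V. Subrahmanyam, Constructive non-commutative rank computation is in deterministic polynomial time, \textit{Comput. Complexity} 27 (2018), 561--593.
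\bibitem{IOS} Y. Iwamasa, T. Oki and T. Soma, Algorithmic aspects of semistability of quiver representations, \textit{Proc. ICALP 2025}; arXiv:2407.06493.
\bibitem{KI} V. Kabanets and R. Impagliazzo, Derandomizing polynomial identity tests means proving circuit lower bounds, \textit{Comput. Complexity} 13 (2004), 1--46.
\bibitem{KL} A. Krokhin and B. Larose, Maximizing supermodular functions on product lattices, with application to maximum constraint satisfaction, \textit{SIAM J. Discrete Math.} 22 (2008), 312--328.
\bibitem{Kuivinen} F. Kuivinen, On the complexity of submodular function minimisation on diamonds, \textit{Discrete Optim.} 8 (2011), 459--477.
\bibitem{Lovasz} L. Lov\'asz, Submodular functions and convexity, in: \textit{Mathematical Programming: The State of the Art}, Springer, 1983, 235--257.
\bibitem{OS} T. Oki and T. Soma, Algebraic algorithms for fractional linear matroid parity via non-commutative rank, \textit{Proc. SODA 2023}; arXiv:2207.07946.
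\bibitem{Schonhage} A. Sch\"onhage, On the power of random access machines, \textit{Proc. ICALP 1979}, 520--529.
\bibitem{Tardos} \'E. Tardos, A strongly polynomial minimum cost circulation algorithm, \textit{Combinatorica} 5 (1985), 247--255.
\bibitem{VV} J.H. Vande Vate, Fractional matroid matchings, \textit{J. Combin. Theory Ser. B} 55 (1992), 133--145.
\end{thebibliography}

\end{document}
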